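\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\Large\bf Betti varieties of conical integrable systems.}
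\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
{\bf Abstract:} We show that every smooth conical algebraic integrable
system becomes, after a hyperk\"ahler rotation, an affine log
Calabi--Yau variety defined over a number field. This extends the passage
from Higgs bundles to character varieties to systems for which
no moduli interpretation is given.
\end{quote}

\tableofcontents

\section{Introduction}

A hyperk\"ahler metric is K\"ahler for three complex structures $I,J,K$
which multiply as the quaternions do. The complex manifolds $(M,I)$ and
$(M,J)$ can be very different. Verbitsky \cite{V} proved that a singular
hyperk\"ahler variety is locally homogeneous, and deduced that its
normalization is a hyperk\"ahler manifold. This makes trianalytic
subvarieties and spaces of bundles into sources of hyperk\"ahler
manifolds. Behind such constructions lie two general questions. Which
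holomorphically symplectic varieties are hyperk\"ahler? And what are
their other complex structures?

We study these questions for varieties which are homogeneous globally.
Let $N$ be a symplectic manifold which is projective over an affine cone
$B$, with a compatible $\C^*$-action scaling the symplectic form. There
are two extreme cases.

In the first, $N\to B$ is birational and $B$ is a symplectic
singularity. Every symplectic singularity is now known to be conical
(\cite{XZ}, after \cite{NO}) and to carry a hyperk\"ahler cone metric
\cite{O}. The general member of the twistor deformation of $N$ is affine
\cite{Ka}.

In the second case, $N\to B$ is a Lagrangian fibration. We then call $N$
a {\bf conical integrable system} (Definition \ref{cis}). The model is
the moduli space of Higgs bundles on a curve. By non-abelian Hodge theory
\cite{H1,S}, it is hyperk\"ahler, and $(N,J)$ is a character variety, the
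``Betti moduli space''. This is an affine variety defined over a number
field, and it does not depend on the complex structure of the curve.
Extensions of the theory, such as \cite{BB,BBMY}, also obtain the Betti
space from the monodromy of connections; see \cite{Bo} for a survey.
Gaiotto, Moore and Neitzke \cite{GMN1,GMN2} predicted that the same
picture holds for the integrable system of any four-dimensional
${\mathcal N}=2$ theory, with line defects supplying the regular
functions. Kontsevich and Soibelman \cite{KS} proposed to construct an
affine variety from an integrable system by wall-crossing. In dimension
two, metrics which do not rely on gauge theory were constructed by Hein
\cite{He}.

Our main result (Theorem \ref{main}) gives every conical integrable
system a Betti variety. There is a complete hyperk\"ahler metric on $N$
for which the $J$-holomorphic functions of exponential growth form a
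finitely generated algebra, with spectrum $(N,J)$. This affine variety is
log Calabi--Yau, its cohomology is of Hodge--Tate type, and it is defined
over a number field. No curve, group or connection enters the proof, and
the singular fibers are arbitrary.

Section \ref{s:grad} proves a sharp gradient estimate for the moment map
$f$ of the circle action. It implies that $\sqrt{1+f}$ is
plurisubharmonic for $J$. In Section \ref{s:aff} we combine this with a
criterion of Demailly to obtain the affine variety. Section \ref{s:field}
shows that the variety is rigid in a suitable sense, and so descends to
$\overline\Q$. These sections apply to any hyperk\"ahler manifold ``of
Hitchin type'' (Definition \ref{ht}). Section \ref{s:metric} supplies a
metric of this type on a conical integrable system.

\section{Preliminaries}

\subsection{Definitions}

We write $dd^c=\frac i2\partial\bar\partial$. The Laplacian $\Delta$ is
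the trace of the Riemannian Hessian. The letters $c,C$ denote positive
constants which may change from line to line.

For a hyperk\"ahler manifold $M$ of real dimension $4n$, let
$\omega_I,\omega_J,\omega_K$ be the K\"ahler forms and $dv$ the volume
form. The forms $\Omega=\omega_J+i\omega_K$ and
$\Omega_J=\omega_K+i\omega_I$ are holomorphically symplectic for $I$ and
$J$, respectively. A closed subset is {\bf trianalytic} if it is complex
analytic for all induced complex structures.

\begin{definition}\label{ht}
A smooth function $f\ge0$ on $M$ is a {\bf rotating potential} if
$\Hess f$ commutes with $I$ and
\begin{equation}\label{pot}
\Hess f(v,v)+\Hess f(Jv,Jv)=2|v|^2\qquad\text{for all }v.
\end{equation}
We say that $M$ is {\bf of Hitchin type} if it is connected and complete,
has finite-dimensional cohomology, and has a rotating potential such that
\[
f\ge c\operatorname{dist}(x_0,\cdot)^2-C,\qquad
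\vol B(x_0,r)\le Cr^{2n}\quad(r\ge1).
\]
\end{definition}

The two conditions on $\Hess f$ say that $\nabla f$ is $I$-holomorphic
and that ${\mathcal L}_{\nabla f}\Omega=2\Omega$. Thus $I\nabla f$ is a
Killing field which rotates $\Omega$. They also give $\Delta f=4n$ and
$\omega_J=2dd^c_Jf$, as Hitchin observed for Higgs bundles \cite{H1}.

\subsection{Conical integrable systems}

\begin{definition}\label{cis}
A {\bf conical integrable system} is a smooth connected variety $N$ of
dimension $2n>0$ with the following data:
\begin{description}
\item[(i)] an algebraic symplectic form $\Omega$;
\item[(ii)] a projective morphism $h:N\to B$, with connected fibers, onto
a normal affine variety of dimension $n$;
\item[(iii)] a $\C^*$-action for which $\Omega$ has weight $m>0$, and
$\cO(B)$ is non-negatively graded with $\C$ in degree zero.
\end{description}
\end{definition}

For $R>0$, we let $R$ act on $N$ as $R^{1/m}\in\C^*$, so that
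$R^*\Omega=R\Omega$. The corresponding holomorphic Euler field is denoted
by ${\mathcal E}$, and the real vector field $\frac12R\partial_R$ by $D$.
The word ``invariant'' refers to the circle in $\C^*$.

Put $\theta=\iota_{\mathcal E}\Omega$, so that $d\theta=\Omega$. A
holomorphic $1$-form on a projective manifold is closed. Therefore every
compact subvariety of $N$ is isotropic, and all fibers of $h$ are
Lagrangian. Let $B^\circ$ be the set of smooth points of $B$ over which
$h$ is a submersion. The fibers over $B^\circ$ are abelian varieties.

\subsection{Results from geometric analysis}\label{ss:an}

On a complete Ricci-flat manifold we use three facts. Balls are centered
at $x_0$.
\begin{description}
\item[(A1)] For a subharmonic function $u\ge0$, the supremum on $B_r$ is
at most $C$ times the average on $B_{2r}$. Here $C$ depends only on the
dimension \cite{LS}.
\item[(A2)] If $u\not\equiv-\infty$ is subharmonic and
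$u\le C(1+\operatorname{dist})$, the average of $|u|$ on $B_r$ is $O(r)$.
This follows from $u\le e^{r^2\Delta}u$ and the two-sided heat kernel
bounds of \cite{LY}.
\item[(A3)] A harmonic function $g$ satisfies
$|\nabla g|(x)\le C\sup_{B(x,1)}|g|$ \cite{CY}.
\end{description}

Next, let $(Y,\omega_0)$ be a compact K\"ahler manifold, and let $\beta$
be the pullback of a K\"ahler form under a morphism to a projective
variety. Consider K\"ahler forms $\omega=\beta+\eps\omega_0+dd^cu$, with
$0<\eps\le1$. Let $\mu$ be the volume form of $\omega$, normalized to mass
one. Suppose that the densities of the measures $\mu$ are bounded in
$L^p$ for some $p>1$. Suppose also that they are bounded below by a fixed
continuous function $\ge0$ vanishing only on a divisor. Then the following
estimates hold uniformly in $\eps$.
\begin{description}
\item[(A4)] The oscillation of $u$ is bounded, and
$\mu(E)\le C\operatorname{Cap}_\eps(E)^2$ for all Borel sets $E$. Here
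$\operatorname{Cap}_\eps$ is the Monge--Amp\`ere capacity of
$\beta+\eps\omega_0$, divided by the total volume \cite{EGZ,DP}. The
second inequality holds for any measures with densities bounded in $L^p$.
\item[(A5)] For some $\gamma>1$ one has
$\|g\|^2_{L^{2\gamma}(\mu)}\le C\int(|\nabla g|_\omega^2+g^2)\,d\mu$
\cite{GPSS}.
\end{description}

\section{Betti varieties}

\subsection{Demailly's criterion}

Let $\rho$ be a smooth strictly plurisubharmonic (psh) exhaustion
function on a connected complex manifold $X$ of dimension $d$. A
holomorphic function $g$ has {\bf finite degree} if
\[
\int_{\rho=r}\log_+|g|\;(dd^c\rho)^{d-1}\wedge d^c\rho=O(r).
\]

\begin{theorem}\label{dem}
(\cite{D}, Th\'eor\`emes 9.1 and 9.1$'$) Assume that
\begin{description}
\item[(a)] $\int_X(dd^c\rho)^d<\infty$;
\item[(b)] the Ricci form of $dd^ce^\rho$ is at least $-dd^c\psi$, for a
continuous function $\psi\le C\rho+C$;
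\item[(c)] the even cohomology of $X$ is finite-dimensional.
\end{description}
Then $X$ is biholomorphic to an affine variety. Its regular functions are
the holomorphic functions which are quotients of two functions of finite
degree.
\end{theorem}

\subsection{The main result}

\begin{theorem}\label{betti}
Let $M$ be a hyperk\"ahler manifold of Hitchin type. Let $A$ be the
algebra of $J$-holomorphic functions $g$ such that
$\log|g|\le C_g(1+\operatorname{dist}(x_0,\cdot))$.
\begin{description}
\item[(i)] The algebra $A$ is finitely generated, and
$(M,J)\to X:=\operatorname{Spec}A$ is a biholomorphism.
\item[(ii)] The form $\Omega_J$ is algebraic on $X$ and has logarithmic
poles at infinity. All logarithmic plurigenera of $X$ are equal to $1$.
\item[(iii)] The mixed Hodge structure on $H^*(X)$ is of Hodge--Tate
type and is split over $\R$.
\item[(iv)] If the class $[\omega_I]$ is rational, $X$ is defined over a
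number field.
\end{description}
\end{theorem}

We call $X$ the {\bf Betti variety} of $M$. By (ii) and (iii), the class
of $\Omega_J^n$ has weight $4n$. So $X$ is a log Calabi--Yau variety with
maximal boundary.

\begin{theorem}\label{main}
(the main result) Let $(N,\Omega)$ be a conical integrable system and $L$
an ample line bundle on $N$. Then $N$ has an invariant hyperk\"ahler
structure of Hitchin type, with the given $I$ and $\Omega$ and with
$[\omega_I]=c_1(L)$. Hence $(N,J)$ is an affine variety with all the
properties (i)--(iv) of Theorem \ref{betti}.
\end{theorem}

In particular, only countably many Betti varieties arise, although
integrable systems vary in continuous families. For Higgs bundles, this is
explained by the fact that the fundamental group of a curve does not
depend on its moduli.

\begin{remark}
For Hitchin's metric on a smooth moduli space of Higgs bundles, traces of
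monodromy have exponential growth. The biholomorphism from $X$ to the
character variety is therefore algebraic, and so is an isomorphism.
Theorem \ref{main} makes it possible to state the $P=W$ conjecture for
every conical integrable system. We do not prove that conjecture. Nor do
we treat singular $N$ or the uniqueness of the metric.
\end{remark}

\section{Gradient estimates}\label{s:grad}

The first estimate is of Cheng--Yau type and needs only a Ricci-flat
K\"ahler metric.

\begin{lemma}\label{rough}
Let $f\ge0$ be a function on a Ricci-flat K\"ahler manifold of real
dimension $4n$. Assume that $\Hess f$ commutes with $I$, that
$\Delta f=4n$, and that $\{f\le t\}$ is compact. Then
\[
|\nabla f|^2(t-f)^{4n}\le C(n)\,t^{4n+1}\qquad\text{on }\{f\le t\}.
\]
\end{lemma}

\pf Put $w=|\nabla f|^2$, and consider a maximum point of
$\log w+4n\log(t-f)$. There $\nabla f$, and hence $I\nabla f$, is an
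eigenvector of $\Hess f$ with eigenvalue $p=2nw/(t-f)$. So
\[
|\Hess f|^2\ge2p^2+\frac{(4n-2p)^2}{4n-2},\qquad |\nabla w|^2=4p^2w.
\]
Bochner's formula gives $\Delta w=2|\Hess f|^2$. The Laplacian of the test
function is non-positive at this point, which means that
\[
\frac{(4n-2p)^2}{2n-1}\le 8np+\frac{p^2}{n}.
\]
This bounds $p$ in terms of $n$. Thus $w\le C(n)t$ at the maximum point.
\epf

On a hyperk\"ahler manifold, we can take the trace over a single
quaternionic line. This gives the exact constant, which is essential
below.

\begin{proposition}\label{sharp}
A proper rotating potential satisfies $|\nabla f|^2\le4f$.
\end{proposition}

\pf By Lemma \ref{rough}, $w=|\nabla f|^2\le C(f+1)$. So for
$a,\delta>0$ the function $\log w-(1+\delta)\log(f+a)$ attains its
maximum. At a maximum point put $e=\nabla f/|\nabla f|$. Then $e$ and $Ie$
are eigenvectors of $\Hess f$ with eigenvalue
\[
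p=\frac{(1+\delta)w}{2(f+a)}.
\]
By \eqref{pot}, $Je$ and $Ke$ are eigenvectors with eigenvalue $2-p$.

Let $\Delta'$ be the trace of the Hessian over $e,Ie,Je,Ke$. Since
$\xi=I\nabla f$ is a Killing field and $w=|\xi|^2$,
\[
\Hess w(v,v)=2|\nabla_v\xi|^2-2\operatorname{Rm}(\xi,v,v,\xi).
\]
The curvature terms for $e,Ie$ add up to
$\operatorname{Rm}(\xi,I\xi,Ie,e)$. Those for $Je,Ke$ add up to
$\operatorname{Rm}(\xi,I\xi,IJe,Je)$. These two numbers are opposite,
because $J$ is parallel and anticommutes with $I$. Hence
$\Delta'w=4p^2+4(2-p)^2$, while $\Delta'f=4$. At the maximum point we
obtain
\[
(2-p)^2+\frac{p^2}{1+\delta}\le2p.
\]
For $\delta=0$ this reads $(p-1)(p-2)\le0$. So $p\le2+O(\delta)$, and
$w\le(4+O(\delta))a^{-\delta}(f+a)^{1+\delta}$ everywhere. Let
$\delta\to0$, and then $a\to0$.
\epf

\section{The affine structure}\label{s:aff}

In this section and the next, $M$ is of Hitchin type, and all complex
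notions refer to $J$. Put $\rho=\sqrt{1+f}$. By Proposition \ref{sharp}
and Definition \ref{ht}, $\rho$ is comparable with
$1+\operatorname{dist}(x_0,\cdot)$.

\begin{lemma}\label{crit}
The function $\rho$ satisfies the hypotheses of Theorem \ref{dem}.
Moreover, $\vol\{\rho<r\}\ge cr^{2n}$ for large $r$.
\end{lemma}

\pf Proposition \ref{sharp} says that $df\wedge d^cf\le2f\,dd^cf$.
Therefore
\[
dd^c\rho=\frac{dd^cf}{2\rho}-\frac{df\wedge d^cf}{4\rho^3}
\ge\frac{dd^cf}{2\rho^3}>0.
\]
By Stokes' theorem,
\[
\int_{\rho<r}(dd^c\rho)^{2n}=(2r)^{-2n}\int_{\rho<r}(dd^cf)^{2n}
=c\,r^{-2n}\vol\{\rho<r\}.
\]
This proves (a) and the lower bound for the volume. As $\omega_J$ is
Ricci-flat, the Ricci form of $dd^ce^\rho$ is $-dd^c\psi$, where
$\psi=2\log\big((dd^ce^\rho)^{2n}/dv\big)$. The inequality
$dd^ce^\rho\le Ce^\rho\omega_J$ gives (b). Condition (c) is part of the
definition.
\epf

Let $X$ be the affine variety given by Theorem \ref{dem}. It remains to
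identify its functions. We need two inequalities of
Chern--Levine--Nirenberg type. Let $T$ be a closed positive current of
bidimension $(1,1)$, and let $\ell$ be a smooth psh function with
$0\le\ell\le C\rho$. Then
\begin{equation}\label{cln}
\begin{aligned}
\int_{\rho<r}dd^c\ell\wedge T&\le C\int_{\rho<2r}dd^c\rho\wedge T,\\
\int_{\rho<r}dd^cf\wedge T&\le Cr\int_{\rho<2r}dd^c\rho\wedge T.
\end{aligned}
\end{equation}
To see this, move $dd^c$ to a cutoff function $\chi(\rho/r)$, and use
\[
\int_{\rho<2r}d\rho\wedge d^c\rho\wedge T=\int(2r-\rho)_+\,dd^c\rho\wedge T.
\]

\begin{proposition}\label{growth}
Let $z=(z_1,\dots,z_l)$ be generators of $\cO(X)$. Then
\[
c\log(2+|z|)\le\rho\le C\log(2+|z|).
\]
In particular, $\cO(X)=A$.
\end{proposition}

\pf On a regular level $\{\rho=r\}$, the measure
$(dd^c\rho)^{2n-1}\wedge d^c\rho$ equals $cr^{-2n}|\nabla f|\,d\sigma$,
where $d\sigma$ is the area measure. For subharmonic $u$, Green's formula
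gives
\[
\int_{f=t}u\,|\nabla f|\,d\sigma
=4n\int_{f<t}u\,dv+\int_{f<t}(t-f)\Delta u\,dv\ge4n\int_{f<t}u\,dv.
\]
So if $g$ has finite degree, the average of $\log_+|g|$ on $B_r$ is
$O(r)$. By (A1), $g\in A$. If $g=g_1/g_2$ is holomorphic and
$g_1,g_2\in A$, the same bound for the average follows from (A2). Thus
$\cO(X)\subset A$, which is the first inequality.

For the second, take a finite morphism $\pi:X\to\C^{2n}$ and put
$\ell=\log(1+|\pi|^2)$. By \eqref{cln} and Lemma \ref{crit},
\[
\int_Xdd^c\rho\wedge(dd^c\ell)^{2n-1}<\infty.
\]
Let $u$ be the sum of $\rho$ over the fibers of $\pi$. It is a positive
psh function on $\C^{2n}$, and $dd^cu$ has finite Fubini--Study mass. By
Jensen's formula its spherical means are $O(\log r)$. Since $u\ge0$, the
same holds for its maxima. Finally, $\rho\le u\circ\pi$.

A holomorphic function of polynomial growth on a smooth affine variety is
regular. So $A\subset\cO(X)$.
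\epf

This proves Theorem \ref{betti} (i). Fix a smooth projective
compactification $\overline X$ whose boundary $Z=\bigcup Z_i$ has simple
normal crossings and supports an effective ample divisor. Choose the
generators $z$ so that $\omega_{FS}=dd^c\log(1+|z|^2)$ extends to a
K\"ahler form on $\overline X$.

\medskip
\noindent{\bf The proof of Theorem \ref{betti} (ii).}
The form $\Omega_J$ is parallel. By (A3), $A$ is closed under its Poisson
bracket. So $\Omega_J$ is algebraic. By \eqref{cln},
\[
\int_{\rho<r}\Omega_J\wedge\overline\Omega_J\wedge\omega_{FS}^{2n-2}
\le C\int_{\rho<r}\omega_J^2\wedge\omega_{FS}^{2n-2}\le Cr^2.
\]
By Proposition \ref{growth}, $(1+|z|)^{-\delta}\Omega_J$ is then square
integrable on $\overline X$ for every $\delta>0$. Hence $\Omega_J$ has at
most simple poles. Being closed, it is logarithmic.

A section of $k(K_{\overline X}+Z)$ has the form
$g\,(\Omega_J^n)^{\otimes k}$, with $g\in A$. The measure $|g|^{2/k}dv$ has
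at most logarithmic poles, so its mass on $\{\rho<r\}$ is $O(r^{2n})$. By
(A1) and the lower bound for the volume, $g$ is bounded. Hence it is
constant.
\epf

\noindent{\bf The proof of Theorem \ref{betti} (iii).}
Let $\sigma$ be the flow of $I\nabla f$ at time $\pi/2$. It is an isometry
which preserves $f$ and sends $\Omega$ to $-\Omega$, hence $J$ to $-J$. So
$g\mapsto\overline{g\circ\sigma}$ preserves $A$. This means that $\sigma$
is an algebraic isomorphism of $X$ with its complex conjugate variety. It
acts trivially on cohomology, being isotopic to the identity. Therefore
Deligne's Hodge filtration \cite{De} satisfies $F^p=\overline{F^p}$. It
follows that only the types $(p,p)$ occur, and that the real subspaces
$F^p\cap W_{2p}$ split the weight filtration.
\epf

\section{The field of definition}\label{s:field}

We now prove Theorem \ref{betti} (iv). We spread $X$ out over
$\overline\Q$ and show that the resulting family is locally trivial.

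Call a component $Z_i$ {\bf essential} if $\Omega_J^n$ has a pole along
it. Let $A_t\subset A$ consist of the functions with poles of order at
most $t$ along the essential components. No condition is imposed along the
other components.

\begin{lemma}\label{finite}
The space $A_t$ is finite-dimensional.
\end{lemma}

\pf Let $s$ be the section defining the union of the other components.
Choose a smooth metric with $|s|\le1$. For $g\in A_t$,
\[
\log_+|g|\le Ct\rho+C_g(1-\log|s|),
\]
where $C$ does not depend on $g$. The measure $dv$ is bounded by $|s|^2$
times a volume form with logarithmic poles. So
$\int_{\rho<r}|\log|s||\,dv=O(r^{2n})$. By (A1),
$\log|g|\le C't\rho+C'_g$, with $C'$ independent of $g$. By Proposition
\ref{growth}, this bounds the poles of $g$ along all components of $Z$.
\epf

The form $\omega_K$ is exact and $[\omega_I]$ is rational. So a non-zero
multiple $\alpha$ of $\Omega_J$ has its periods in $(2\pi i)^2\Z$. We
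express this condition by algebraic identities.

Put $Z_i^\circ=Z_i\setminus\operatorname{Sing}Z$. Integrating $\alpha$
over tubes around loops in $Z_i^\circ$, we see that its residue has
periods in $2\pi i\Z$. The residue is a logarithmic form, so
\begin{equation}\label{res}
\operatorname{Res}_{Z_i}\alpha=d\log g_i
\end{equation}
for an invertible regular function $g_i$ on $Z_i^\circ$.

Let $\Gamma$ be an algebraic $1$-cycle on $\overline X$, transversal to
$Z$, which has degree zero on each $Z_i$. Join its points of intersection
with each $Z_i$ by paths in $Z_i^\circ$. Replace the small discs around
these points by tubes over the paths. The result is a $2$-cycle in $X$.
The period of $\alpha$ over it is $\pm2\pi i$ times a logarithm of
$\prod_ig_i(\Gamma\cdot Z_i)$. Thus
\begin{equation}\label{prod}
\prod_ig_i(\Gamma\cdot Z_i)=1.
\end{equation}

These cycles, together with the tubes over loops, span $H_2(X,\Q)$.
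Indeed, the tubes over loops span the kernel of
$H_2(X,\Q)\to H_2(\overline X,\Q)$. Moreover, $H^{2,0}(\overline X)$
injects into $W_2H^2(X)$, so it vanishes by (iii). Hence
$H_2(\overline X,\Q)$ is spanned by algebraic curves.

Spread out $\overline X$, $Z$, $\alpha$, the $g_i$ and finitely many
cycles $\Gamma$ over a smooth irreducible affine $\overline\Q$-variety
$S$. We get a family $\cX\subset\overline\cX\to S$, whose fiber at a
$\overline\Q$-generic complex point is $X$. We shrink $S$ freely. The
identities \eqref{res} and \eqref{prod} hold on every fiber. So the periods
of $\alpha$ on a spanning set of cycles stay in $(2\pi i)^2\Z$, and the
class $[\alpha]$ is flat for the Gauss--Manin connection.

Let $\partial$ be a vector field on $S$. Choose logarithmic lifts $\xi_a$
of $\partial$ on an affine cover of $\overline\cX$. The cocycle
$\iota_{\xi_a-\xi_b}\alpha$ represents the component of
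$\nabla_\partial[\alpha]$ in $\operatorname{gr}_F^1$, which is zero. So it
equals $\eta_a-\eta_b$, for some relative logarithmic $1$-forms $\eta_a$.
The fields
\[
\xi=\xi_a-\alpha^{-1}\eta_a
\]
glue to a regular lift of $\partial$ to $\cX$. At the general point of an
essential component, $\alpha$ is non-degenerate on the logarithmic tangent
bundle. So $\xi$ is logarithmic there, and it does not increase the order
of poles along essential components.

Take $t$ such that $A_t$ generates $A$, and take such a lift for each
member of a frame of $TS$. By Lemma \ref{finite}, after shrinking $S$, the
space $A_t$ spreads out to a free $\cO(S)$-module of finite rank. This
module generates $\cO(\cX)$ and is stable under the lifts. Thus $\cX$ is
a closed subvariety of a vector bundle on $S$, and the lifts are
restrictions of fiberwise linear vector fields. Their flows give linear
isomorphisms between nearby fibers of $\cX$. Since $S(\C)$ is connected,
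$X$ is isomorphic to the fiber at any point of $S(\overline\Q)$. Theorem
\ref{betti} is proven.
\epf

\section{Metrics of Hitchin type on integrable systems}\label{s:metric}

Let $N$ and $L$ be as in Theorem \ref{main}. We begin with Ricci-flat
metrics having small fibers, as in \cite{GW,T}. We show that they are
almost hyperk\"ahler, uniformly up to the singular fibers. This allows us
to magnify them at the vertex of $B$ until the fibers have size one.

\subsection{The potential on the base}

Put $\overline B=\operatorname{Proj}\cO(B)[s]$, with $\deg s=1$, and
\[
\overline N=\big(N\times\C\setminus h^{-1}(0)\times\{0\}\big)/\C^*.
\]
This is a compactification of $N$ with quotient singularities. A
linearized power of $L$ extends to $\overline N$ and is ample over
$\overline B$. Let $Y\to\overline N$ be an equivariant resolution which is
an isomorphism over $N$. By adding boundary divisors to $c_1(L)$, we
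obtain an invariant K\"ahler form $\omega_0$ on $Y$ whose class on $N$ is
$c_1(L)$.

Let $f_0$ be the function whose $\omega_0$-gradient is $4D$ and whose
minimum on $h^{-1}(0)$ is zero. It is bounded. Put
\[
dv=\frac{(\Omega\wedge\overline\Omega)^n}{4^n(n!)^2},\qquad
V=\int_{F_b}\frac{\omega_0^n}{n!},\qquad
\cK(b)=\frac1V\int_{F_b}\frac i2\,\theta\wedge\bar\theta\wedge
\frac{\omega_0^{n-1}}{(n-1)!},
\]
where $F_b$ is the fiber over $b$, taken as a cycle. The function $\cK$
is the special K\"ahler potential \cite{F,H2}. We also regard it as a
function on $N$.

\begin{lemma}\label{K}
The function $\cK$ is continuous, invariant and psh. It is positive
outside the vertex, and $D\cK=\cK$. On $B^\circ$ the form $dd^c\cK$ is
K\"ahler, and
\begin{equation}\label{push}
V\,dd^c\cK=h_*\frac{\Omega\wedge\overline\Omega\wedge\omega_0^{n-1}}
{4(n-1)!},\qquad h_*dv=V\,\frac{(dd^c\cK)^n}{n!}.
\end{equation}
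The norm of a covector at $b\in B^\circ$ equals the norm of its
Hamiltonian vector field on $F_b$, taken in the flat metric of class
$[\omega_0]$.
\end{lemma}

\pf Fiber integrals are continuous because $h$ is equidimensional and $B$
is normal \cite{Ki}. Homogeneity holds because $\theta$ has weight one and
is closed on the fibers. For $b\ne0$, the field ${\mathcal E}$ is not
tangent to the Lagrangian subvariety $F_b$. So $\theta|_{F_b}\ne0$, and
$\cK(b)>0$.

The first formula follows from
$dd^c(\frac i2\theta\wedge\bar\theta)=\frac14\Omega\wedge\overline\Omega$.
It says that the isomorphism $T_bB\to H^0(F_b,\Omega^1)$ defined by
$\Omega$ is an isometry. The remaining assertions follow from this.
\epf

By homogeneity, $\log\cK$ is psh. So $\chi(\cK)$ is psh whenever
$\chi(e^s)$ is convex and increasing in $s$. For smooth $\chi$, its
Monge--Amp\`ere measure is
$(\chi')^{n-1}(\chi'+\cK\chi'')(dd^c\cK)^n$.

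\subsection{Ricci-flat metrics with small fibers}

An {\bf $\eps$-solution} on an invariant open subset of $N$ is a K\"ahler
form
\[
\omega=\eps\omega_0+dd^c\phi,\qquad\frac{\omega^{2n}}{(2n)!}=\eps^ndv,
\]
with $\phi$ smooth and invariant. It is Ricci-flat. We attach two
functions to it:
\[
f=\eps f_0+D\phi,\qquad q=\eps|\Omega|^2_\omega-n.
\]
We have $\nabla f=4D$. So $f$ increases along the scaling orbits,
$\Hess f$ commutes with $I$, and $\Delta f=4n$. On a sublevel set of $\cK$
we have $f\ge0$.

In a suitable unitary coframe,
$\sqrt\eps\,\Omega=\sum a_ie_i\wedge e_{n+i}$, with $a_i>0$ and
$\prod a_i=1$. The {\bf defect} $q=\sum a_i^2-n$ is therefore
non-negative. If it is small, all the $a_i$ are close to $1$. By Bochner's
formula, $q$ is subharmonic. If $q=0$, then $\Omega$ is parallel and the
metric is hyperk\"ahler.

If $\omega$ is an $\eps$-solution, then $R^{-2}R^*\omega$ is an
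$\eps R^{-2}$-solution. Its defect is $R^*q$, and its potential is
\begin{equation}\label{scale}
R^{-2}R^*\phi+O(\eps R^{-2}|\log R|).
\end{equation}

Fix an invariant K\"ahler form $\beta$ on $\overline B$ such that
$\beta=dd^c\kappa$ on $B$, with $\kappa-9\log(1+\cK)$ bounded. We pull it
back to $Y$. For a function $\phi$ with $\phi-\kappa$ bounded, $dd^c\phi$
stands on $Y$ for $\beta+dd^c(\phi-\kappa)$. The next lemma is a form of
Ko\l odziej's stability argument \cite{Ko}.

\begin{lemma}\label{stab}
Let $g$ be a continuous psh function on $B$ with $g-\kappa$ bounded, and
let $W\subset Y$ be open. Let $\eps_j\omega_0+dd^c\phi_j$ be K\"ahler forms
near $\overline W$, with $\eps_j\le1$. Assume that their volume forms are
$\eps_j^n\mu_j$, where the densities of the $\mu_j$ are bounded in $L^p$,
$p>1$. If $\phi_j\ge g$ on $\partial W$ and $(g-\phi_j)_+\to0$ in measure,
then $\sup_W(g-\phi_j)_+\to0$.
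\end{lemma}

\pf Let $|g-\kappa|\le a$. Let $u$ be $(\beta+\eps_j\omega_0)$-psh on $Y$,
with $-1\le u\le0$. For $0<\tau<1$, the function
$g_\tau=(1-\tau)g+\tau(\kappa+u-a)$ lies between $g-(2a+1)\tau$ and $g$.
Apply the comparison principle on $\{\phi_j<g_\tau-s\}$, for $s>0$. The
volume of the class $\beta+\eps_j\omega_0$ is comparable with $\eps_j^n$.
So
\[
\tau^{2n}\operatorname{Cap}_{\eps_j}\{\phi_j<g-s-(2a+1)\tau\}
\le Cy_j(s),\qquad y_j(s):=\mu_j\{\phi_j<g-s\}.
\]
By (A4), $y_j(s+(2a+1)\tau)\le C\tau^{-4n}y_j(s)^2$. For fixed $s$ we have
$y_j(s)\to0$. De Giorgi's iteration then shows that, for large $j$, the
function $y_j$ vanishes at $s+Cy_j(s)^{1/4n}$.
\epf

\begin{proposition}\label{top}
Put $\eps_j=4^{-j}$. There are $\eps_j$-solutions on $\{\cK<7\}$ such that
$\phi_j\to\cK$, $f_j\to\cK$ and $q_j\to0$, uniformly on $\{\cK\le4\}$.
\end{proposition}

\pf {\it Step 1: the equation.} Choose a smooth function $\chi$ with
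$\chi(e^s)$ strictly convex and increasing. We require $\chi(t)=t$ for
$t\le8$, and $\chi(t)=9\log(1+t)+\text{const}$ for large $t$. Put
\[
g=\chi(\cK),\qquad\mu=(\chi')^{n-1}(\chi'+\cK\chi'')\,dv.
\]
Then $h_*\mu=V(dd^cg)^n/n!$. In an orbifold chart at infinity, $\mu$ is
comparable with $|s|^{2m-2}$ times Lebesgue measure. So its density on $Y$
lies in $L^p$ for some $p>1$, and has a lower bound as in Subsection
\ref{ss:an}.

Approximate $\mu$ in $L^p$ by smooth invariant volume forms $\mu_j$ which
keep such a lower bound and equal $dv$ on $\{\cK\le7\}$. The volume of
$\beta+\eps_j\omega_0$ is $\eps_j^n(\mu(Y)+o(1))$. For large $j$ we can
therefore arrange that it equals $\eps_j^n\mu_j(Y)$. Yau's theorem
\cite{Y} gives invariant K\"ahler forms
$\omega_j=\eps_j\omega_0+dd^c\phi_j$ on $Y$ with volume forms
$\eps_j^n\mu_j$. By (A4), we may take $u_j=\phi_j-g$ uniformly bounded.

{\it Step 2: the potentials.} Put $\omega_j'=\eps_j\omega_0+dd^cg$.
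Integration by parts gives
\begin{equation}\label{I}
\int du_j\wedge d^cu_j\wedge(\omega_j')^{2n-1}
\le\int u_j\big((\omega_j')^{2n}-\omega_j^{2n}\big).
\end{equation}
After division by $\eps_j^n$, the two measures on the right converge in
total variation. Their limits are absolutely continuous and have the same
direct image on $B$. Every $L^1$-limit of $\phi_j-\kappa$ is $\beta$-psh,
hence constant on the fibers. So the right side of \eqref{I} is
$o(\eps_j^n)$.

On compact subsets of $h^{-1}(B^\circ)$ we have
$(\omega_j')^{2n-1}\ge c\eps_j^n\omega_0^{2n-1}$. So $du_j\to0$ in $L^2$ on
these subsets. After adding constants, $u_j\to0$ in $L^1(Y)$. Hartogs'
lemma and Lemma \ref{stab}, with $W=Y$, show that $\phi_j\to\cK$ uniformly
on $\{\cK\le7\}$. The function $f_j=D\phi_j+O(\eps_j)$ is monotone along
the scaling orbits. Comparing it with difference quotients of $\phi_j$, we
find that $f_j\to\cK$ uniformly on $\{\cK\le6\}$.

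{\it Step 3: the integral of the defect.} Let $\zeta\ge0$ be a smooth
function on $B$, supported in $\{\cK<7\}$ and equal to $1$ on
$\{\cK\le6\}$. We have
\begin{equation}\label{def}
\int\zeta\,(q_j+n)\,dv=\eps_j^{1-n}\int\zeta\,
\frac{\Omega\wedge\overline\Omega\wedge\omega_j^{2n-2}}{4(2n-2)!}.
\end{equation}
Consider a product of $\Omega\wedge\overline\Omega$ with $2n-2$ factors
taken from $\beta$, $\eps_j\omega_0$, $\omega_j$ and $\omega_j'$. It is a
positive measure, and its mass on compact subsets of $N$ is
$O(\eps_j^{n-1})$. Indeed, move each $dd^c$ in turn to a cutoff function
coming from $B$. This reduces the claim to products of $\beta$ and
$\eps_j\omega_0$. For these it holds because
$\Omega\wedge\beta^n=0$, the fibers being Lagrangian.

One more integration by parts shows that replacing $\omega_j$ by
$\omega_j'$ changes the right side of \eqref{def} by
$O(\sup_{\cK\le7}|u_j|)=o(1)$. After this replacement, the right side tends
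to
\[
\int\zeta\,\frac{\Omega\wedge\overline\Omega\wedge\omega_0^{n-1}}{4(n-1)!}
\wedge\frac{(dd^c\cK)^{n-1}}{(n-1)!}=n\int\zeta\,dv,
\]
by \eqref{push}. Hence $\int\zeta q_j\,dv\to0$.

{\it Step 4: the supremum of the defect.} We work in $\{\cK<6\}$. By Lemma
\ref{rough} with $t=11/2$, the gradients $|\nabla f_j|$ are uniformly
bounded on $\{f_j\le5\}$. So functions of $f_j$ can serve as cutoff
functions in Moser's iteration for the subharmonic function $q_j$. With
the Sobolev inequality (A5), this gives
\[
\sup_{f_j\le9/2}q_j\le C\int_{f_j\le5}q_j\,dv\longrightarrow0.
\]
For large $j$, the set $\{f_j\le9/2\}$ contains $\{\cK\le4\}$.
\epf

\subsection{Magnification}

Call an $\eps$-solution defined near $\{\cK\le4\}$ {\bf close} if
$|\phi-\cK|\le1/100$ on $\{\cK\le4\}$. For small $\eps$, difference
quotients along the scaling orbits show that a close solution satisfies
\begin{equation}\label{fb}
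f>5/2\ \text{ near }\{\cK=3\},\qquad f\le C\ \text{ on }\{\cK\le3\}.
\end{equation}

\begin{lemma}\label{dh}
For any sequence of close $\eps_j$-solutions with $\eps_j\to0$, and any
$0<t\le5/2$, the $dv$-volume of $\{\cK<3,\ f_j<t\}$ tends to that of
$\{\cK<t\}$.
\end{lemma}

\pf Up to a constant factor, $f_j$ is a moment map for the circle action.
By \eqref{fb}, its sublevel sets in question are relatively compact. By
the Duistermaat--Heckman formula \cite{DH}, their symplectic volumes are
determined by the data at the fixed points. So the $dv$-volume in question
equals $\eps_j^nP(t/\eps_j)$. Here the function $P$ depends only on $N$ and
$[\omega_0]$, and it is a polynomial for large values of the argument. The
solutions of Proposition \ref{top} show that its leading term is
$t^n\int_{\cK<1}dv$.
\epf

\begin{proposition}\label{step}
There is $\eps_0>0$ with the following property. Let $\omega$ be a close
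$\eps$-solution with $\eps\le\eps_0$, and with $q\le\eps_0$ on
$\{\cK\le4\}$. Then $|\phi-\cK-a|\le1/1000$ on $\{\cK\le1\}$, for some
constant $a$.
\end{proposition}

\pf Take any sequence of close solutions with $\eps_j\to0$ and
$\sup q_j\to0$. It is enough to find a subsequence for which $\phi_j-\cK$
tends to a constant, uniformly on $\{\cK\le1\}$. We may assume that
$\phi_j\to\phi_\infty$ in $L^1$. The limit is a bounded invariant psh
function, so it comes from $B$.

We claim that $\phi_\infty-\cK$ is psh. Work in a coordinate chart of
$B^\circ$. Let $u$ be a constant $(1,0)$-vector field, and let $\tilde u$
be a smooth lift of it. Let $v$ be the fiberwise translation-invariant
vertical field which is Hamiltonian for the covector dual to $u$ under
$dd^c\cK$. Then $|\Omega(v,\tilde u)|=|u|_\cK^2$. Since $q_j\to0$,
\[
2|u|_\cK^2\le(1+o(1))\big(|\tilde u|^2_{\omega_j}
+\eps_j^{-1}|v|^2_{\omega_j}\big).
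\]
Average this inequality over the fibers with respect to Haar measure. By
Lemma \ref{K}, the average of $\eps_j^{-1}|v|^2_{\omega_j}$ is exactly
$|u|_\cK^2$. The average of $|\tilde u|^2_{\omega_j}$ converges weakly to
the Levi form of $\phi_\infty$ on $u$. So $dd^c\phi_\infty\ge dd^c\cK$ on
$B^\circ$. The claim follows, since $\phi_\infty-\cK$ is bounded.

An invariant psh function increases along the scaling orbits. So
$D\phi_\infty\ge\cK$. By monotonicity along the orbits,
$f_j\to D\phi_\infty$ in measure on $\{\cK<3\}$. Lemma \ref{dh} now shows
that, for $t\le5/2$, the subset $\{D\phi_\infty\le t\}$ of $\{\cK\le t\}$
has full measure. Hence $D\phi_\infty=\cK$ on $\{\cK<5/2\}$. There the psh
function $\phi_\infty-\cK$ is constant along the $\C^*$-orbits. It
descends to $\operatorname{Proj}\cO(B)$, and so is constant.

Subtract this constant from the $\phi_j$. Then $|\phi_j-\cK|\le1/50$, and
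$\phi_j\to\cK$ in $L^1$ on $\{\cK<5/2\}$. Hartogs' lemma gives the required
upper bound. For the lower bound, apply Lemma \ref{stab} with
$W=\{\cK<2\}$ and $g=\chi_1(\cK)$. Here $\chi_1(t)=t$ for $t\le1$ and
$\chi_1(t)=1+\log t$ for $1\le t\le2$. For $t\ge2$ we continue $\chi_1$
with slope $9$ in $\log t$. On $W$ we have $g\le\cK$. On $\partial W$ we
have $\phi_j\ge2-1/50>g$.
\epf

\noindent{\bf The proof of Theorem \ref{main}.}
Decrease $\eps_0$ if necessary. In the situation of Proposition
\ref{step}, formula \eqref{scale} with $R=1/2$ shows that the rescaled
$4\eps$-solution is again close, after a constant is added to its
potential. Its defect has not increased. So the step can be repeated as
long as $\eps\le\eps_0$.

Apply this to the solutions of Proposition \ref{top}, and rescale them to
$\eps=1$. We obtain $1$-solutions $\omega_j=\omega_0+dd^c\phi_j$ on
$\{\cK\le4^{j+1}\}$, with $\sup q_j\to0$. There is $i_0$, independent of
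$j$, such that their rescalings by $R=2^i$ are close for all
$i_0\le i\le j$. Thus the $\phi_j$, suitably normalized, are uniformly
bounded on compact subsets of $N$. By \eqref{fb},
\begin{equation}\label{fK}
c\cK-C\le f_j\le C\cK+C\qquad\text{on }\{\cK\le3\cdot4^j\}.
\end{equation}

Fix $t$, and let $j$ be large. By Lemma \ref{rough}, $|\nabla f_j|$ is
bounded on $\{f_j\le t\}$, uniformly in $j$. Put
$\tau=\tr_{\omega_j}\omega_0$. For a large constant $a$, the Chern--Lu
inequality gives
\[
\tr_{\omega_j}dd^c\big(\log\tau-a\phi_j+2\log(t-f_j)\big)
\ge\tau-\frac{C_t}{(t-f_j)^2}.
\]
The maximum principle bounds $\tau(t-f_j)^2$. Since the volume form is
fixed, $\omega_j$ is uniformly equivalent to $\omega_0$ on compact sets. By
the Evans--Krylov and Schauder estimates, a subsequence converges smoothly
to a $1$-solution $\omega$ on all of $N$. Its defect is zero, so it is
hyperk\"ahler.

The function $f$ of this solution is a rotating potential, because
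$\nabla f=4D$. It satisfies \eqref{fK}, so it is proper. By Proposition
\ref{sharp}, the function $\sqrt{1+f}$ is Lipschitz. Hence the metric is
complete, and $B(x_0,r)\subset\{\cK\le Cr^2\}$ for $r\ge1$. By homogeneity
the last set has volume $Cr^{2n}$. Finally,
$|D|=|\nabla f|/4\le C\sqrt{1+\cK}$. Integrating along the scaling orbits,
we get $\operatorname{dist}(x_0,\cdot)\le C\sqrt{1+\cK}$. Together with
\eqref{fK}, this shows that $N$ is of Hitchin type.
\epf

The desingularization theorem of \cite{V} makes the construction
compatible with subvarieties.

\begin{corollary}
Let $N'\subset N$ be an irreducible trianalytic subvariety preserved by
$\C^*$. Then $N'$ is an algebraic subvariety of the Betti variety of $N$.
Its normalization is a hyperk\"ahler manifold of Hitchin type, whose Betti
variety is the normalization of this subvariety.
\end{corollary}

\pf Let $\dim_\C N'=2k$. The volume form of $N'$ is a multiple of
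$(\Omega\wedge\overline\Omega)^k$. By homogeneity, $N'\cap\{\rho<r\}$ has
volume $O(r^{2k})$. As in Lemma \ref{crit}, this gives
$\int_{N'}(dd^c_J\rho)^{2k}<\infty$. By \eqref{cln}, $N'$ has finite
Fubini--Study volume, so it is algebraic \cite{St}.

By \cite{V}, the normalization is a hyperk\"ahler manifold, and it is
immersed in $N$. It is complete, since it is finite over $N$. The field
$\nabla f$ is tangent to it, so $f$ restricts to a rotating potential. The
distance estimate along the scaling orbits applies to it unchanged. Its
cohomology is finite-dimensional, since it is an algebraic variety. So it
is of Hitchin type. By Proposition \ref{growth}, its holomorphic functions
of exponential growth are those of polynomial growth in $z$.
\epf

\end{document}
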